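# Realizing the geodesic approximation for wave maps in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study wave maps from $\mathbb R^{1+2}$ to $S^2$ whose energy exceeds that of a static solution by $O(\varepsilon^2)$. We prove that on the time scale $1/\varepsilon$ they follow geodesics in the space of rational maps, with the moduli of infinite inertia held fixed. This confirms a conjecture made by Ward in 1985. The theorem holds in every degree, assumes no symmetry, and allows initial data that are not tangent to the moduli space. For a single lump we also find how its size and phase move on the longer time scale $\varepsilon^{-1}\sqrt{\log(1/\varepsilon)}$.

## 1. Introduction

A wave map $u:\mathbb R\times\mathbb R^2\to S^2\subset\mathbb R^3$ is a mechanical system with infinitely many degrees of freedom. Its energy is
$$\mathcal E=\tfrac12\int|\partial_tu|^2dx+E(u),\qquad E(u)=\tfrac12\int|\nabla u|^2dx,$$
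and its equation of motion can be written as the conservation law
$$\partial_t(u\times\partial_tu)=\sum_{j=1}^2\partial_j(u\times\partial_ju).\tag{1.1}$$
Among maps of degree $k\ge1$, the minimum of $E$ is $4\pi k$. It is attained on the manifold $M$ of rational maps, also called lumps.

Suppose that $\mathcal E-4\pi k=O(\varepsilon^2)$. In the slow time $\tau=\varepsilon t$ the excess energy, divided by $\varepsilon^2$, is
$$\tfrac12\int|\partial_\tau u|^2dx+\varepsilon^{-2}\big(E(u)-4\pi k\big).$$
The second term is a large potential constraining the motion to $M$. Following Manton's proposal for monopoles [M], Ward [W] conjectured that slow solutions follow geodesics of the metric defined by the first term. Some tangent vectors to $M$ are not square integrable, and the corresponding moduli should stay frozen (see also [L]).

Three features of the plane stand in the way of a proof. The frequencies of the oscillations normal to $M$ reach down to zero. The metric is infinite in some directions. Finally, the equation is energy critical, and solutions with arbitrarily small excess energy can blow up.

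We prove Ward's conjecture, and we do so without assuming that the initial data are tangent to $M$. In finite dimensions such a statement would be false. Normal oscillations with energy comparable to that of the tangential motion generally contribute an extra potential to the limiting dynamics [RU, Ta, B, FH].

The method comes from the work of Froese and Herbst [FH] on holonomic constraints. Energy bounds place the motion in a thin neighbourhood of the constraint manifold. The normal variable is dilated, so that it becomes a fast linear oscillator. Tangential momenta have time derivatives that are bounded uniformly in the large parameter, and the terms that remain are averaged over the oscillator. Here we build the tangential momenta from the current $u\times\partial_tu$. The force exerted by the normal oscillations is then a compact quadratic form. Since the oscillator has continuous spectrum, the average of this force is zero.

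The geodesic approximation was first justified by Stuart, for vortices [St1] and for monopoles [St2]. The monopole problem also lacks a spectral gap, but its moduli have finite inertia. The closest result to ours is due to Speight [Sp], who proved Ward's conjecture with the plane replaced by a flat torus. There the normal frequencies are bounded below [HS] and the metric is finite. These theorems concern data tangent to the moduli space at leading order. Compactness arguments for constrained motion are developed by Bornemann [B], and for vortices by Demoulini and Stuart [DS].

In the plane, Rodnianski and Sterbenz [RS] and Raphaël and Rodnianski [RR] follow a shrinking lump all the way to blow-up, under equivariant symmetry. Krieger, Miao and Schlag [KMS] study non-equivariant perturbations of certain blow-up solutions. Linhart and Sadun [LS] compared numerical solutions with geodesics of a metric cut off at a large radius. We know of no earlier proof of the geodesic approximation in the plane without symmetry.

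Sections 2 and 3 state the results. Sections 4 and 5 treat arbitrary degree, and Sections 6 and 7 treat a single lump.

## 2. Slow motion: arbitrary degree

Put $z=x_1+ix_2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, and let
$$\sigma(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2}.$$
For $k\ge1$, let $M$ be the set of maps $\phi=\sigma\circ w$ with $w$ a rational function of $z$ of degree $k$. It is a manifold of real dimension $4k+2$. Its elements extend smoothly to the Riemann sphere $\hat{\mathbb C}$ and satisfy
$$\Delta\phi+|\nabla\phi|^2\phi=0,\qquad E(\phi)=4\pi k.\tag{2.1}$$

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2=L^2(\mathbb R^2;\mathbb R^3)$. Let $H_0$ and $H_1$ be the Hilbert spaces with norms
$$\|v\|_0=\|\langle x\rangle^{-2}v\|,\qquad \|v\|_1^2=\|\nabla v\|^2+\|v\|_0^2 .$$

Let $Z_\phi=T_\phi M\cap L^2$, and let $P_\phi$ be the orthogonal projection of $L^2$ onto $Z_\phi$. We will see in Section 4 that the spaces $Z_\phi$ are tangent to a foliation of $M$. Its leaves are obtained by fixing the value and the differential of $\phi$ at $\infty$. The $L^2$ inner product is a Riemannian metric on each leaf, and a curve $\gamma$ in a leaf is a geodesic when $\gamma''\perp Z_\gamma$.

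By a *weak solution* we mean a map into $S^2$ with $\partial_tu,\nabla u\in L^\infty_tL^2_x$ that satisfies (1.1) in distributions and obeys $\mathcal E(t)\le\mathcal E(0)$. For such a map, $u(t)-u(0)$ is Lipschitz in $L^2$. The current $J=u\times\partial_tu$ and the velocity $\partial_tu=J\times u$ are weakly continuous in $L^2$. Global weak solutions were constructed by Shatah [Sh]. We do not need uniqueness.

**Theorem 2.1.** *Let $\gamma:[0,T]\to M$ be a geodesic in a leaf. Let $u_\varepsilon$ be weak solutions on $[0,T/\varepsilon]$ with*
$$\mathcal E(0)\le4\pi k+C_0\varepsilon^2.\tag{2.2}$$
*Suppose that, as $\varepsilon\to0$,*
$$u_\varepsilon(0)\to\gamma(0)\ \text{ in }L^2_{\rm loc},\qquad \varepsilon^{-1}P_{\gamma(0)}\partial_tu_\varepsilon(0)\to\gamma'(0).$$
*Then, uniformly for $0\le\tau\le T$,*
$$\|u_\varepsilon(\tau/\varepsilon)-\gamma(\tau)\|_1\to0,\qquad \|\varepsilon^{-1}P_{\gamma(\tau)}\partial_tu_\varepsilon(\tau/\varepsilon)-\gamma'(\tau)\|\to0.\tag{2.3}$$
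*If in addition $\mathcal E(0)=4\pi k+\frac12\varepsilon^2\|\gamma'(0)\|^2+o(\varepsilon^2)$, then (2.3) also holds with the projection omitted.*

*Remark.* Ward's conjecture is the case $u_\varepsilon(0)=\gamma(0)$, $\partial_tu_\varepsilon(0)=\varepsilon\gamma'(0)$. The theorem also covers the velocity $\varepsilon\eta$ for any square integrable field $\eta$ with $\eta\cdot\gamma(0)=0$. Only $P_{\gamma(0)}\eta$ affects the limit.

*Remark.* For $k=2$, the maps $\sigma(a/(z^2-b))$ with $a>0$ and $b$ real form a totally geodesic surface in a leaf. Indeed, they form a component of the fixed set of the isometries $w(z)\mapsto w(-z)$ and $w(z)\mapsto\overline{w(\bar z)}$. Along a geodesic crossing $b=0$, the poles $\pm\sqrt b$ meet and leave at right angles. The theorem shows that wave maps follow this scattering process.

*Remark.* We obtain no rate of convergence, and we make no claim at the time when a geodesic leaves $M$. Near that time the true motion is known to depart from the geodesic one [RS, RR].

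## 3. Slow motion: a single lump

For $k=1$, the maps with $\phi(\infty)=(0,1)$ are
$$\phi_{a,c}=\sigma\Big(\frac a{z-c}\Big),\qquad a\in\mathbb C\setminus\{0\},\quad c\in\mathbb C.$$
The centre $c$ is a coordinate on the leaf. The parameter $a$, which gives the size and phase of the lump, is frozen in Theorem 2.1. It does move on a longer time scale. Set
$$\Lambda=\log(1/\varepsilon),$$
and write $f_\perp\in\mathbb C$ for the first component of $f\in\mathbb C\times\mathbb R$.

**Theorem 3.1.** *Let $k=1$ and $a_0,b\in\mathbb C$, and suppose that $a_0+\theta b\ne0$ for $0\le\theta\le\Theta$. Let $u_\varepsilon$ be weak solutions on $[0,\Theta\sqrt\Lambda/\varepsilon]$ satisfying (2.2). Suppose that $u_\varepsilon(0)\to\phi_{a_0,0}$ in $L^2_{\rm loc}$ and*
$$\frac1{4\pi\varepsilon\sqrt\Lambda}\int_{1<|x|<1/\varepsilon}\frac{(\partial_tu_\varepsilon(0))_\perp}{\bar z}\,dx\to b.\tag{3.1}$$
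*Then there are centres $c_\varepsilon(\theta)=O(\sqrt\Lambda)$ such that, uniformly for $0\le\theta\le\Theta$,*
$$\big\|u_\varepsilon\big(\theta\sqrt\Lambda/\varepsilon,\ \cdot+c_\varepsilon(\theta)\big)-\phi_{a_0+\theta b,\,0}\big\|_1\to0 .$$

*Remark.* The left side of (3.1) is bounded under the other hypotheses, so it always converges along a subsequence. Every value of $b$ occurs. For instance, take as initial velocity the variation of $\phi_{a,0}$ in the direction $\delta a=\varepsilon b/\sqrt\Lambda$, cut off at radius $1/\varepsilon$.

**Corollary 3.2.** *Suppose that the initial data in Theorem 2.1 or Theorem 3.1 are smooth. Then for small $\varepsilon$ the classical solution exists on the whole time interval of that theorem.*

## 4. Expressions for the energy and the force

From now on $K$ is a compact subset of $M$, and constants may depend on $K$ and $C_0$.

The spaces $H_0$ and $H_1$ are $L^2(\hat{\mathbb C})$ and $H^1(\hat{\mathbb C})$, so the inclusion $H_1\subset H_0$ is compact. By conformal invariance, the integrations by parts below produce no boundary terms. A smooth function on $\hat{\mathbb C}$ has gradient $O(\langle x\rangle^{-2})$. The function itself is $O(\langle x\rangle^{-2})$ if it vanishes to second order at $\infty$.

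Fix $\phi\in M$. A *tangent field* is a map $\eta$ with $\eta\cdot\phi=0$. Tangent fields are sections of the complex line bundle $\phi^*TS^2$, on which $i$ acts as $\phi\times$. This bundle has degree $2k$ over $\hat{\mathbb C}$. Let $\nabla^\phi_j\eta$ be the tangential part of $\partial_j\eta$, and put
$$D=\nabla_1^\phi+i\nabla_2^\phi,\qquad \beta=\tfrac12|\nabla\phi|^2 .$$
Since $\phi\times\partial_1\phi=\partial_2\phi$, the curvature is $[\nabla^\phi_1,\nabla^\phi_2]=-i\beta$. Therefore
$$D^*D=-\sum_j(\nabla_j^\phi)^2-\beta,\qquad DD^*=-\sum_j(\nabla_j^\phi)^2+\beta.\tag{4.1}$$
The field $D^*D\eta$ is the tangential part of $-\Delta\eta-|\nabla\phi|^2\eta$. For tangent $\eta\in H_1$ we have
$$\int\big(|\nabla\eta|^2-|\nabla\phi|^2|\eta|^2\big)dx=\|D\eta\|^2.\tag{4.2}$$

The kernel of $D$ in $H_1$ is the space of holomorphic sections over $\hat{\mathbb C}$. It has complex dimension $2k+1$ and contains $T_\phi M$, so it equals $T_\phi M$. The value and first derivative of such a section at $\infty$ can be prescribed freely, and the section is in $L^2$ exactly when both vanish. Thus taking the holomorphic $1$-jet at $\infty$ is a submersion on $M$, and $Z_\phi$ is the kernel of its differential. This gives the foliation described in Section 2.

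If $\xi$ is a smooth section of the bundle $Z$ and $\omega=\phi\times\xi$, it follows that
$$\xi,\ \omega\text{ and their derivatives along }M\text{ are }O(\langle x\rangle^{-2}),\text{ uniformly on }K.\tag{4.3}$$
In particular $P_\phi$ is norm continuous in $\phi$.

We need a second projection, onto all of $T_\phi M$. Let $\Pi_\phi:H_0\to T_\phi M$ be the projection whose kernel is
$$\Big\{v:\ \int|\nabla\phi|^2\,v\cdot\xi\,dx=0\ \text{ for all }\xi\in T_\phi M\Big\}.$$
It depends smoothly on $\phi$, and its definition is invariant under translations of the plane and rotations of the target. From (4.2) and the compactness of $H_1\subset H_0$ we obtain
$$\|\eta\|_1\le C\|D\eta\|\qquad\text{for tangent }\eta\in H_1\text{ with }\Pi_\phi\eta=0.\tag{4.4}$$

**Lemma 4.1.** *Let $\phi\in K$, and let $u=\phi+v$ take values in $S^2$, with $v\in H_1$. Then*
$$E(u)-4\pi k=\tfrac12\int\big(|\nabla v|^2-|\nabla\phi|^2|v|^2\big)dx.\tag{4.5}$$
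*For $\xi\in T_\phi M$ and $\omega=\phi\times\xi$, define the force*
$$F=-\sum_j\int\partial_j\omega\cdot(u\times\partial_ju)\,dx .$$
*Then*
$$|F|\le C\|\xi\|_1\|v\|_0\|v\|_1.\tag{4.6}$$

*Proof.* Since $|u|=|\phi|=1$, we have $2\phi\cdot v=-|v|^2$. By (2.1),
$$\int\nabla\phi\cdot\nabla v=\int|\nabla\phi|^2\phi\cdot v=-\tfrac12\int|\nabla\phi|^2|v|^2,$$
which gives (4.5).

Now expand $F$ in powers of $v$. The term of order zero vanishes because $\phi\times\nabla\phi$ is divergence free. Using $\omega\times\phi=\xi$ and (2.1), the linear term is
$$\int\omega\cdot(v\times\Delta\phi+\phi\times\Delta v)=\int v\cdot(\Delta\xi+|\nabla\phi|^2\xi).$$
Differentiating (2.1) along $M$ gives $\Delta\xi+|\nabla\phi|^2\xi=-2(\nabla\phi\cdot\nabla\xi)\phi$. Hence
$$F=\int(\nabla\phi\cdot\nabla\xi)|v|^2-\sum_j\int\partial_j\omega\cdot(v\times\partial_jv).$$
The gradients of $\phi$, $\xi$ and $\omega$ are $O(\langle x\rangle^{-2})$, and all norms on $T_\phi M$ are equivalent. This proves (4.6). ∎

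The next lemma takes the place of averaging over a harmonic oscillator. We use two known facts about operators on $L^2(\mathbb R^2)$ with a smooth real vector potential $\alpha$.

* The Dirac operator with vector potential $\alpha$ is essentially self-adjoint on $C_0^\infty$ [C].
* If $W$ is smooth and real and $|\mathrm{curl}\,\alpha|+|W|=o(|x|^{-1})$, then $(-i\nabla-\alpha)^2+W$ has no positive eigenvalues [IU].

**Lemma 4.2.** *Fix $\phi\in M$ and $g\in L^2$. There is a function $r(S)$, tending to $0$ as $S\to\infty$, with the following property. Let $\eta\in L^\infty([0,S];H_1)$ be a tangent field with $\partial_s\eta\in L^\infty([0,S];L^2)$, and suppose that $\partial_s^2\eta+D^*D\eta=0$. Then*
$$\frac1S\int_0^S\Big(\|(1-\Pi_\phi)\eta\|_0^2+|((1-P_\phi)\partial_s\eta,g)|^2\Big)ds\le r(S)\big(\|D\eta(0)\|^2+\|\partial_s\eta(0)\|^2\big).$$

*Proof.* The pair $\psi=(D\eta,\partial_s\eta)$ of square integrable tangent fields solves
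$$\partial_s\psi=A\psi,\qquad A=\begin{pmatrix}0&D\\-D^*&0\end{pmatrix}.$$
In a smooth unit frame over $\mathbb R^2$, $iA$ is a Dirac operator whose magnetic field has modulus $\beta=O(|x|^{-4})$. So $A$ is essentially skew-adjoint on $C_0^\infty$, and $\psi(s)=e^{sA}\psi(0)$.

If $A\psi=i\mu\psi$ with $\mu\neq0$, then $D^*D\psi_2=\mu^2\psi_2$. By (4.1) and the second fact above, $\psi=0$. By (4.1) again, $D^*$ has no kernel in $L^2$, while the kernel of $D$ in $L^2$ is $Z_\phi$. The projection $P_c$ onto the continuous subspace of $A$ is therefore given by
$$P_c\psi=(D\eta,\ (1-P_\phi)\partial_s\eta).$$

By (4.4), the map $D\eta\mapsto(1-\Pi_\phi)\eta$ is well defined and bounded from a closed subspace of $L^2$ into $H_1$. Hence it is compact into $H_0$. The integrand in the lemma thus has the form $\|Be^{sA}P_c\psi(0)\|^2$ for a fixed compact real-linear operator $B$.

The conclusion is now the uniform version of the RAGE theorem [RSi], whose proof we recall. By norm approximation it is enough to treat $B=(f,\cdot)$. Put $f_s=e^{-sA}P_cf$. The positive operator $S^{-1}\int_0^S(f_s,\cdot)f_s\,ds$ has squared Hilbert–Schmidt norm
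$$S^{-2}\int_0^S\!\!\int_0^S|(f_s,f_{s'})|^2\,ds\,ds'.$$
This tends to zero by Wiener's theorem, since the spectral measure of $P_cf$ has no atoms. ∎

## 5. Proofs of theorems in arbitrary degree

Two propositions come first. One provides the energy bounds in a neighbourhood of $M$, and the other carries out the averaging.

Consider the bundle over $M$ with fibre $\ker\Pi_\phi\subset H_0$. By the inverse function theorem, $(\phi,v)\mapsto\phi+v$ is a diffeomorphism from a neighbourhood of $K\times\{0\}$ onto a neighbourhood of $K$ in $H_0$. Write $\phi=\pi(u)$ for the first component of its inverse. Then $d\pi(\phi)=\Pi_\phi$, and the first two derivatives of $\pi$ are bounded near $K$.

We call a weak solution *confined* on a time interval if, on that interval,
$$u=\phi+v,\qquad \phi=\pi(u)\in K,\qquad \|v\|_0\le\delta.$$
Here $\delta>0$ is a small constant depending on $K$.

**Proposition 5.1.** *If $\delta$ is small enough, then a confined solution satisfying (2.2) obeys $E(u)\ge4\pi k$ and*
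$$\|v\|_1+\|\partial_tu\|+\|\dot\phi\|_1\le C\varepsilon,\qquad \|\dot\phi-\Pi_\phi\partial_tu\|_1\le C\varepsilon^2.\tag{5.1}$$

*Proof.* We first show that
$$\|v\|_1^2\le C\,(E(u)-4\pi k).\tag{5.2}$$
Local stability estimates of this kind are known (see [DSW]), but the proof is short. If (5.2) fails for every $\delta$ and $C$, there are $\phi_n\to\phi$ in $K$ and $v_n\ne0$ with $|\phi_n+v_n|=1$ and
$$\Pi_{\phi_n}v_n=0,\qquad \|v_n\|_0\to0,\qquad E(\phi_n+v_n)-4\pi k\le\|v_n\|_1^2/n.$$
By (4.5), $\eta_n=v_n/\|v_n\|_0$ is bounded in $H_1$. A subsequence converges weakly in $H_1$ and strongly in $H_0$ to some $\eta$ with $\|\eta\|_0=1$ and $\Pi_\phi\eta=0$. Since $2\phi_n\cdot\eta_n=-|v_n||\eta_n|\to0$ in $L^1_{\rm loc}$, the field $\eta$ is tangent. Lower semicontinuity in (4.5), together with (4.2), gives $D\eta=0$. This contradicts (4.4).

The bounds on $v$ and $\partial_tu$ follow from (5.2) and the energy inequality. The curve $u(t)$ is Lipschitz in $H_0$, so $\dot\phi=d\pi(u)\partial_tu$ almost everywhere. Since $d\pi(u)=\Pi_\phi+O(\|v\|_0)$, the remaining bounds follow. ∎

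We now regard $\phi_\varepsilon$ and $v_\varepsilon$ as functions of $\tau=\varepsilon t$, and denote $d/d\tau$ by a prime. Put
$$y_\varepsilon=\varepsilon^{-1}\partial_tu_\varepsilon,\qquad\zeta_\varepsilon=P_{\phi_\varepsilon}y_\varepsilon.$$

**Proposition 5.2.** *Let $\varepsilon\to0$ along a sequence. Let $u_\varepsilon$ satisfy (2.2) and be confined on $[0,T_\varepsilon/\varepsilon]$, where $T_\varepsilon\le T$. Then for every compact set $G\subset L^2$,*
$$\int_0^{T_\varepsilon}\Big(\varepsilon^{-2}\|v_\varepsilon\|_0^2+\sup_{g\in G}|(y_\varepsilon-\zeta_\varepsilon,g)|^2+\|\phi_\varepsilon'-\zeta_\varepsilon\|_1^2\Big)d\tau\to0.\tag{5.3}$$

*Proof.* By (5.1),
$$\phi_\varepsilon'-\zeta_\varepsilon=\Pi_{\phi_\varepsilon}(y_\varepsilon-\zeta_\varepsilon)+O(\varepsilon).$$
The first term on the right is determined by inner products with functions $|\nabla\phi|^2\xi$ that range over a compact subset of $L^2$. So the third term in (5.3) is controlled by a term of the second kind. Since $y_\varepsilon$ is bounded, it is also enough to consider a single $g$. Set
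$$f_\varepsilon=\varepsilon^{-2}\|v_\varepsilon\|_0^2+|(y_\varepsilon-\zeta_\varepsilon,g)|^2$$
on $[0,T_\varepsilon]$, and $f_\varepsilon=0$ afterwards. These functions are uniformly bounded.

We may pass to subsequences. The curves $\phi_\varepsilon$ are uniformly Lipschitz, so we may assume that $T_\varepsilon\to T'$ and that $\phi_\varepsilon(\tau)$ converges for each $\tau<T'$. For $S>0$ let
$$h_S(\tau)=\limsup_{\varepsilon\to0}\frac1S\int_0^Sf_\varepsilon(\tau+\varepsilon s)\,ds.$$
Averaging in $s$ changes $\int f_\varepsilon\,d\tau$ by $O(\varepsilon S)$. By Fatou's lemma,
$$\limsup_{\varepsilon\to0}\int f_\varepsilon\,d\tau\le\int_0^{T'}h_S(\tau)\,d\tau .$$
By dominated convergence, it suffices to show that $h_S(\tau)\to0$ as $S\to\infty$, for each fixed $\tau<T'$.

Fix $\tau$ and $S$, and pass to a subsequence that attains the upper limit. Write $\bar\phi_\varepsilon=\phi_\varepsilon(\tau)$, and let $\phi$ be its limit. We dilate about $\bar\phi_\varepsilon$ by setting
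$$\eta_\varepsilon(s)=\varepsilon^{-1}\big(u_\varepsilon(\tau/\varepsilon+s)-\bar\phi_\varepsilon\big),\qquad0\le s\le S.$$
By (5.1),
$$\|\eta_\varepsilon(s)\|_1\le C(1+s),\qquad\|\partial_s\eta_\varepsilon\|\le C.$$
Along a further subsequence, $\eta_\varepsilon\to\eta$ in $C([0,S];H_0)$, and the first derivatives converge weakly. The limit is a tangent field, because $2\bar\phi_\varepsilon\cdot\eta_\varepsilon=-\varepsilon|\eta_\varepsilon|^2$.

Equation (1.1) becomes
$$\partial_s(u_\varepsilon\times\partial_s\eta_\varepsilon)=\sum_j\partial_j\big(\eta_\varepsilon\times\partial_j\bar\phi_\varepsilon+u_\varepsilon\times\partial_j\eta_\varepsilon\big).\tag{5.4}$$
The maps $u_\varepsilon(\tau/\varepsilon+s)$ are bounded and converge to $\phi$ in $L^2_{\rm loc}$, so we can pass to the limit. The result is
$$\phi\times\partial_s^2\eta=\phi\times(\Delta\eta+|\nabla\phi|^2\eta),$$
that is, $\partial_s^2\eta+D^*D\eta=0$.

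The right side of (5.4) is bounded in $H^{-1}$. Therefore $\partial_s\eta_\varepsilon(s)\to\partial_s\eta(s)$ weakly in $L^2$ for every $s$. Moreover, Taylor's formula for $\pi$ gives
$$\varepsilon^{-1}v_\varepsilon(\tau+\varepsilon s)=(1-\Pi_{\bar\phi_\varepsilon})\eta_\varepsilon(s)+O(\varepsilon(1+S)^2)\quad\text{in }H_0 .$$
Thus $f_\varepsilon(\tau+\varepsilon s)$ converges boundedly to the integrand of Lemma 4.2.

Finally, $\|D\eta(0)\|+\|\partial_s\eta(0)\|\le C$ with $C$ independent of $S$. The lemma gives $h_S(\tau)\le Cr(S)$, where $r$ depends only on $\phi$ and $g$. ∎

*Proof of Theorem 2.1.* Let $K$ be a compact neighbourhood of $\gamma([0,T])$ in $M$. The initial positions are bounded maps, so they converge in $H_0$. Hence $u_\varepsilon$ is initially confined for small $\varepsilon$. Let $T_\varepsilon\le T$ be the largest number such that $u_\varepsilon$ is defined and confined on $[0,T_\varepsilon/\varepsilon]$. We will show that
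$$\sup_{\tau\le T_\varepsilon}\big(\|\phi_\varepsilon-\gamma\|_1+\|\zeta_\varepsilon-\gamma'\|\big)\to0.\tag{5.5}$$
It is enough to show that every sequence $\varepsilon\to0$ has a subsequence along which (5.5) holds.

Let $\xi$ be a smooth section of $Z$, and put $\omega=\phi\times\xi$. Define the tangential momentum
$$m_\varepsilon(\tau)=\int\omega(\phi_\varepsilon)\cdot(u_\varepsilon\times y_\varepsilon)\,dx=\big(y_\varepsilon,\ \omega(\phi_\varepsilon)\times u_\varepsilon\big).$$
By (4.3), $\|\omega\times v_\varepsilon\|\le C\|v_\varepsilon\|_0$. Since $\omega\times\phi=\xi$, we get
$$m_\varepsilon=(\zeta_\varepsilon,\xi(\phi_\varepsilon))+O(\varepsilon).\tag{5.6}$$

The function $\omega(\phi_\varepsilon)$ is Lipschitz in time with values in $H^1(\mathbb R^2)$, so it can be used as a test function in (1.1). Writing $d\omega$ for the derivative along $M$, we obtain
$$m_\varepsilon'=\big(y_\varepsilon,\ (d\omega\,\phi_\varepsilon')\times u_\varepsilon\big)+\varepsilon^{-2}F.\tag{5.7}$$
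By (4.6) and (5.1),
$$\varepsilon^{-2}|F|\le C\varepsilon^{-1}\|v_\varepsilon\|_0\le C .$$
Thus $m_\varepsilon$ is Lipschitz, uniformly in $\varepsilon$.

Choose finitely many sections $\xi$ that span $Z$ over $K$. By the Arzelà–Ascoli theorem and (5.6), there is a subsequence along which $T_\varepsilon\to T'$ and $(\phi_\varepsilon,\zeta_\varepsilon)$ converges uniformly to a continuous curve $(\phi,\zeta)$ in the bundle $Z$. Here we extend the curves as constants past their final times. The hypotheses give
$$\phi(0)=\gamma(0),\qquad\zeta(0)=\gamma'(0).$$
By (5.3), $\phi'=\zeta$ on $[0,T']$. In particular $\phi$ stays in one leaf.

We next pass to the limit in (5.7). By (5.3), the force term tends to zero in $L^1(d\tau)$. In the other term we make three replacements in turn.

1. Replace $u_\varepsilon$ by $\phi_\varepsilon$. By (4.3), the error is $O(\varepsilon)$.
2. Replace $\phi_\varepsilon'$ by $\zeta_\varepsilon$. The error is at most $C\|\phi'_\varepsilon-\zeta_\varepsilon\|_1$.
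3. Replace $y_\varepsilon$ by $\zeta_\varepsilon$. The error is the inner product of $y_\varepsilon-\zeta_\varepsilon$ with $(d\omega\,\zeta_\varepsilon)\times\phi_\varepsilon$, which stays in a compact subset of $L^2$.

By (5.3), all three errors tend to zero in $L^1(d\tau)$. Differentiating $\xi=\omega\times\phi$ gives
$$d\xi\,\zeta=(d\omega\,\zeta)\times\phi+\omega\times\zeta,$$
and the last term is pointwise orthogonal to $\zeta$. We conclude that
$$\frac d{d\tau}\big(\phi',\xi(\phi)\big)=\big(\phi',\,d\xi\,\phi'\big)$$
for each of the chosen sections. Hence $\phi$ is $C^2$ and $\phi''\perp Z_\phi$. By uniqueness of geodesics, $\phi=\gamma$ on $[0,T']$. This proves (5.5).

For small $\varepsilon$, the point $\phi_\varepsilon(T_\varepsilon)$ lies in the interior of $K$, and $\|v_\varepsilon\|_0\le C\varepsilon<\delta$. So confinement cannot end before the time interval does. Now (2.3) follows from (5.5), (5.1) and the continuity of $P_\phi$.

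Under the additional energy hypothesis, the inequality $E(u_\varepsilon)\ge4\pi k$ gives $\|y_\varepsilon\|^2\le\|\gamma'(0)\|^2+o(1)$. Geodesics have constant speed, so
$$\|y_\varepsilon-\zeta_\varepsilon\|^2=\|y_\varepsilon\|^2-\|\zeta_\varepsilon\|^2\to0$$
uniformly. ∎

## 6. More expressions, for a single lump

On the longer time scale we need to control $v$ at large distances. For $r\ge2$,
$$\int_{|x|<r}|v|^2\le Cr^2\log r\,\|v\|_1^2,\qquad\int_{|x|<r}\frac{|v|^2}{\langle x\rangle^2}\le C(\log r)^2\|v\|_1^2.\tag{6.1}$$
To see this, note that the means of $v$ over two adjacent dyadic annuli differ by at most a constant times the $L^2$ norm of $\nabla v$ on their union. By the Schwarz inequality, the mean over the $j$th annulus is at most $C\sqrt j\,\|v\|_1$. Now apply the Poincaré inequality on each annulus and sum.

Let $k=1$. For $p\in\mathbb C\times\{0\}$ with $|p|\le1$, let $R_p$ be the rotation through the angle $|p|$ about the axis $p$. We use coordinates $(p,a,c)$ on $M$ given by
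$$\phi=R_p\phi_{a,c},$$
and we keep $a$ in a compact subset of $\mathbb C\setminus\{0\}$. Put $e=\phi(\infty)$ and $\rho=\langle x-c\rangle$.

For $h\in\{1,i\}$, let $\xi$ be the derivative of $\phi$ with respect to $a$ in the direction $h$, and let $\omega=\phi\times\xi$. This $\xi$ lies in $T_\phi M$ but not in $L^2$. For $|z-c|>1$,
$$\phi-e=R_p\Big(\frac{2a}{z-c},0\Big)+O(\rho^{-2}),\qquad \xi=R_p\Big(\frac{2h}{z-c},0\Big)+O(\rho^{-2}).\tag{6.2}$$
The $1$-jet of $\omega$ at $\infty$ does not depend on $a$. Hence
$$|\phi-e|+|\omega|\le C\rho^{-1},\qquad|\nabla\phi|+|\nabla\omega|+|\partial_a\omega|\le C\rho^{-2}.\tag{6.3}$$

Let $\mathbf 1_\varepsilon$ be the characteristic function of the annulus $1<|x|<1/\varepsilon$. Suppose that $|c|\le C\sqrt\Lambda$ and $|p|\le C\varepsilon\sqrt\Lambda$. Then (6.2) gives, with norms taken over the disc $|x|<2\Lambda/\varepsilon$,
$$\big\|\phi-e-(2a/z,0)\mathbf 1_\varepsilon\big\|+\big\|\xi-(2h/z,0)\mathbf 1_\varepsilon\big\|\le C\sqrt{\log\Lambda}.\tag{6.4}$$
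Indeed, moving the centre to $0$ costs $C\sqrt{\log(2+|c|)}$. Removing the rotation costs $C|p|\sqrt\Lambda$, and the region $|x|>1/\varepsilon$ contributes $C\sqrt{\log\Lambda}$.

If the parameters depend on time and $\Omega$ is the angular velocity of $R_p$, then
$$\partial_t\omega=-\dot c\cdot\nabla\omega+\partial_a\omega\,\dot a+\Omega\times\omega.\tag{6.5}$$
The last term decays only like $\rho^{-1}$, but it is nearly orthogonal to the current. More precisely, if $u=\phi+v$ and $J\perp u$, then
$$|(\Omega\times\omega)\cdot J|\le C|\dot p|\,|J|\,\big(\rho^{-2}+\rho^{-1}|v|+\rho^{-1}|p|\big).\tag{6.6}$$
To prove this, observe that
$$|\Omega\cdot e|\le C|p||\dot p|,\qquad |\omega\cdot e|=|\omega\cdot(e-\phi)|\le C\rho^{-2}.$$
Up to terms allowed in (6.6), $\Omega\times\omega$ is therefore a multiple of $e$ of size at most $C|\dot p|\rho^{-1}$. Also $|e\cdot J|=|(e-u)\cdot J|\le(C\rho^{-1}+|v|)|J|$.

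Finally, for any $\nu\in\mathbb R^2$,
$$\big(\nu\cdot\nabla\phi,\ (\nu\cdot\nabla\omega)\times\phi\big)=(\nu\cdot\nabla\phi,\ \nu\cdot\nabla\xi)=0.\tag{6.7}$$
The first equality comes from $\xi=\omega\times\phi$. The second holds because $\|\nu\cdot\nabla\phi\|^2=4\pi|\nu|^2$ does not depend on $a$.

## 7. Proofs of theorems for a single lump

*Proof of Theorem 3.1.* We drop the subscript $\varepsilon$ on $u$. Let $\mathcal N\subset\mathbb C\setminus\{0\}$ be a compact neighbourhood of the segment $\{a_0+\theta b:0\le\theta\le\Theta\}$.

The equation, the energy and the condition $\Pi_\phi v=0$ are all invariant under translations. We can therefore recentre at $c(t)$ and apply Proposition 5.1. This continues the decomposition
$$u=R_p\phi_{a,c}+v$$
as long as $a\in\mathcal N$ and $|p|\le1$. Let $t_\varepsilon\le\Theta\sqrt\Lambda/\varepsilon$ be the largest time up to which $u$ is defined and these conditions hold. From now on $\|v\|_0$ and $\|v\|_1$ denote the norms of $v(\cdot+c)$. On $[0,t_\varepsilon]$,
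$$\|v\|_1+\|\partial_tu\|+|\dot p|+|\dot a|+|\dot c|\le C\varepsilon,\qquad|c|\le C\sqrt\Lambda.\tag{7.1}$$

The initial parameters converge to $(0,a_0,0)$. By rotating the target we may assume that $p(0)=0$. This changes the left side of (3.1) by $o(1)$ and does not affect the conclusion.

We first bound $p$. In $L^2$ of the disc $|x|<1/\varepsilon$, each of $\phi-e$, $v$ and $u(t)-u(0)$ has norm at most $C\sqrt\Lambda$, by (6.3), (6.1) and (7.1). The same is then true of the constant $e(t)-e(0)$. Consequently
$$|p|\le C\varepsilon\sqrt\Lambda,\tag{7.2}$$
and (6.4) applies.

Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ for $|x|\le\Lambda/\varepsilon$ and to $0$ for $|x|\ge2\Lambda/\varepsilon$, with $|\nabla\chi|\le C\varepsilon/\Lambda$. With $\omega$ as in Section 6 and $J=u\times\partial_tu$, put
$$m(t)=\int\chi\,\omega\cdot J\,dx.$$
The main step is to show that this momentum is nearly conserved.

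**Lemma 7.1.** *Uniformly on $[0,t_\varepsilon]$, we have $m(t)-m(0)=o(\varepsilon\sqrt\Lambda)$.*

*Proof.* Call a function of $t$ *negligible* if the integral of its modulus over any interval $I\subset[0,t_\varepsilon]$ of length at most $1/\varepsilon$ is $o(\varepsilon)$, uniformly in $I$. Since $O(\sqrt\Lambda)$ such intervals cover $[0,t_\varepsilon]$, it suffices to show that $\dot m$ is negligible.

After a translation, the solution is confined on $I$ to a fixed compact subset of $M$. Proposition 5.2 applies to every sequence of such intervals, so its conclusion holds uniformly in $I$. For $k=1$, the space $Z_\phi$ is spanned by $\partial_1\phi$ and $\partial_2\phi$. It follows that the functions
$$\varepsilon\|v\|_0,\qquad\varepsilon|\dot p|,\qquad\varepsilon|\dot a|,\qquad\varepsilon\sup_{g\in G}\big|(\partial_tu+\dot c\cdot\nabla\phi,\ g(\cdot-c))\big|\tag{7.3}$$
are negligible, for any compact $G\subset L^2$.

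Testing (1.1) with $\chi\omega$ gives
$$\dot m=\int\chi\,\partial_t\omega\cdot J\,dx+F+\sum_j\int\partial_j((1-\chi)\omega)\cdot(u\times\partial_ju)\,dx.$$
By (4.6), $|F|\le C\varepsilon\|v\|_0$, which is negligible.

In the last integral write
$$u\times\nabla u=\phi\times\nabla\phi+(v\times\nabla\phi+u\times\nabla v).$$
The first part is divergence free and contributes nothing. The second has $L^2$ norm at most $C\varepsilon$. By (6.3), $\|\nabla((1-\chi)\omega)\|\le C\varepsilon/\Lambda$. So the last integral is $O(\varepsilon^2/\Lambda)$, which is negligible.

In the first integral we use (6.5). By (6.3), the term containing $\dot a$ is $O(\varepsilon|\dot a|)$. By (6.6), (6.1) and (7.2), the term containing $\Omega$ is at most $C\varepsilon|\dot p|(1+\varepsilon\Lambda)$. Both are negligible. What remains is
$$-\big(\partial_tu,\ \chi\,(\dot c\cdot\nabla\omega)\times u\big).$$
Replacing $\chi$ by $1$ and $u$ by $\phi$ causes an error $O(\varepsilon^3)$. After translation by $c$, the functions $\varepsilon^{-1}(\dot c\cdot\nabla\omega)\times\phi$ lie in a compact subset of $L^2$. By (7.3), we may therefore replace $\partial_tu$ by $-\dot c\cdot\nabla\phi$ with a negligible error. The resulting expression vanishes by (6.7). ∎

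To finish the proof of the theorem we express $m$ in terms of $a$. Define
$$Y(t)=\int_{1<|x|<1/\varepsilon}\frac{u(t)_\perp}{\bar z}\,dx .$$
We have $m=(\partial_tu,\ \chi\xi+\chi\,\omega\times v)$, and $\|\chi\,\omega\times v\|\le C\varepsilon\Lambda$ by (6.1). Thus (6.4) gives
$$m=2\,\mathrm{Re}(\bar h\,\dot Y)+O(\varepsilon\sqrt{\log\Lambda}).$$
Apply Lemma 7.1 with $h=1$ and $h=i$, and use (3.1). We obtain, uniformly on $[0,t_\varepsilon]$,
$$\dot Y(t)=4\pi\varepsilon\sqrt\Lambda\,(b+o(1)).\tag{7.4}$$

We can also evaluate $Y$ directly from $u=e+(\phi-e)+v$. The constant $e$ contributes zero. By (6.4) and the Schwarz inequality, $\phi-e$ contributes
$$4\pi\Lambda a+O(\sqrt{\Lambda\log\Lambda}).$$
By (6.1) and (7.1), the contribution of $v$ on a dyadic annulus $r<|x|<2r$ is at most $C(r+\sqrt\Lambda)\,\varepsilon\sqrt\Lambda$. Summing over dyadic $r\le1/\varepsilon$ gives $O(\sqrt\Lambda)$. Hence
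$$Y(t)=4\pi\Lambda\,(a(t)+o(1)).\tag{7.5}$$

Integrating (7.4) and comparing with (7.5), we find that
$$a(t)=a_0+\frac{\varepsilon t}{\sqrt\Lambda}\,b+o(1)$$
uniformly on $[0,t_\varepsilon]$. For small $\varepsilon$, therefore, $a$ stays in the interior of $\mathcal N$, while $|p|<1$ by (7.2). So $t_\varepsilon$ is the end of the time interval. The theorem follows from (7.1) and (7.2). ∎

*Proof of Corollary 3.2.* Tao [T] proved global regularity for smooth wave maps from $\mathbb R^{1+2}$ to $S^2$ of small energy. With finite speed of propagation, this has the following standard consequence. There are absolute constants $e_0,c_0>0$ such that smooth data with energy at most $e_0$ in every disc of radius $r$ have a smooth solution for a time $c_0r$.

The proofs of Theorems 2.1 and 3.1 use a solution only up to a stopping time. They therefore give the same conclusions, on the interval of definition, for solutions defined on shorter closed intervals.

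The limiting lumps form a compact family modulo translations. Choose $r$ so that each of them has energy at most $e_0/4$ in every disc of radius $r$. For small $\varepsilon$, the initial data then satisfy the local energy bound, by (5.1).

Suppose that along a sequence $\varepsilon\to0$ the classical solution breaks down at a time $t^*_\varepsilon$ within the stated interval. Then $t_\varepsilon^*\ge c_0r$. Apply the relevant theorem on $[0,t^*_\varepsilon-c_0r/2]$. For small $\varepsilon$, the solution at the end of this interval has energy at most $e_0$ in every disc of radius $r$. It therefore continues smoothly beyond $t_\varepsilon^*$, a contradiction. ∎
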